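# Null form estimates and local existence for Dirichlet-wave equations on general domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Klainerman–Machedon null form estimates for the Dirichlet problem on $C^{1,1}$ domains in $\mathbb R^3$ with a Lipschitz metric, with no convexity hypothesis. We obtain local well-posedness in $H^s$ for $s>3/2$ for systems of wave map type, and for $s>11/6$ for general null forms. The first exponent is the scaling exponent. The second is optimal for Lipschitz metrics, and it cannot be lowered below $5/3$ even in the Euclidean ball.

## 1. Introduction

We study the null form estimates
$$
\begin{aligned}
\|Q(u,v)\|_{H^1([0,1]\times\Omega)}&\le C\,\|u[0]\|_{\mathcal H^2}\|v[0]\|_{\mathcal H^2},\\
\|Q(u,v)\|_{L^2([0,1]\times\Omega)}&\le C\,\|u[0]\|_{\mathcal H^1}\|v[0]\|_{\mathcal H^2},
\end{aligned}\tag{1.1}
$$
for solutions of $\Box u=\partial_t^2u-\Delta_gu=0$ that vanish on $\partial\Omega$, together with refinements that give local existence below $H^2$. With $x_0=t$, the form $Q$ is one of
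$$
Q_0(u,v)=\partial_tu\,\partial_tv-g^{ij}\partial_iu\,\partial_jv,\qquad
Q_{\alpha\beta}(u,v)=\partial_\alpha u\,\partial_\beta v-\partial_\beta u\,\partial_\alpha v .
$$

Throughout, $\Omega\subset\mathbb R^3$ is open, with compact (possibly empty) $C^{1,1}$ boundary. The metric $g$ is time independent, Lipschitz on $\mathbb R^3$, and uniformly comparable to the Euclidean metric. We let $A=\sqrt{-\Delta_g}$ with Dirichlet conditions, and put
$$
u[t]=(u(t),\partial_tu(t)),\qquad \|(u_0,u_1)\|_{\mathcal H^s}=\|(1+A)^su_0\|_{L^2}+\|(1+A)^{s-1}u_1\|_{L^2}.
$$
For $3/2<s\le2$, the space $\mathcal H^s$ consists of the pairs in $H^s\times H^{s-1}$ that vanish on $\partial\Omega$.

The estimates (1.1) are due to Klainerman and Machedon [8] in Minkowski space, and to Sogge [17] for smooth metrics. Smith and Sogge [15] proved them for smooth, strictly geodesically concave boundaries, and for metrics of bounded curvature. Tataru [18] treated metrics with two derivatives in $L^1_tL^\infty_x$ and no boundary. We need no condition on the shape of the boundary, and only one derivative of the metric.

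**Theorem 1.1.** *The estimates (1.1) hold for all $\Omega$, $g$ and $Q$ as above.*

Now consider the system
$$
\Box u^i=F^i(u)=\sum_{j,k}a^i_{jk}(t,x)\,\Gamma^i_{jk}(u)\,B^i_{jk}(u^j,u^k),\qquad u|_{\partial\Omega}=0,\tag{1.2}
$$
where the $a^i_{jk}$ are bounded and Lipschitz, the $\Gamma^i_{jk}$ are smooth, and each $B^i_{jk}$ is a linear combination of null forms. The main theorem of [15] is local existence in $\mathcal H^2$ for concave boundaries. Its deduction from the linear estimates in [15, §4] does not use concavity, so Theorem 1.1 extends it to all smooth boundaries.

In Minkowski space, local well-posedness for $s>3/2$ was proved in [9]. For wave maps on curved backgrounds, the subcritical range was reached by Geba [5] and, in two dimensions, by Gavrus, Jao and Tataru [4]. These two papers, like [18], allow time-dependent metrics, but they require bounds on second derivatives and exclude boundaries. We know of no earlier result for general data below $H^2$ in the presence of a boundary. Our main result is the following.

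**Theorem 1.2.** *Suppose that either*

*(a) $3/2<s<2$ and each $B^i_{jk}$ is a multiple of $Q_0$, or*

*(b) $11/6<s<2$.*

*Then for every $R>0$ there is $T>0$ such that, whenever $\|u[0]\|_{\mathcal H^s}\le R$, the system (1.2) has a solution with $u[\cdot]\in C([0,T];\mathcal H^s)$. It is unique among restrictions of elements of the space $\mathcal X$ of Section 4, and it depends Lipschitz continuously on the data.*

Part (a) covers the whole range above scaling. One might hope for the same range for all null forms, at least on smooth domains. This is false.

**Theorem 1.3.** *Consider the system $\Box u=\Box v=0$, $\Box z=Q_{0k}(u,v)$, with $z[0]=0$. In each of the following cases there are data $u[0],v[0]\in\mathcal H^s$ for which $z[\cdot]\notin L^\infty([0,T];\mathcal H^s)$ for every $T>0$.*

*(a) $\Omega$ is the Euclidean unit ball, $k=3$, and $3/2<s<5/3$.*

*(b) $\Omega=\mathbb R^3$, $g$ is a certain fixed Lipschitz metric, $k=2$, and $3/2<s<11/6$.*

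Thus Theorem 1.2(b) is sharp up to the endpoint. If only smooth metrics and boundaries are allowed, the threshold for general null forms lies in $[5/3,11/6]$, and we do not determine it.

The proofs use no parametrix. As in [16] and [1], we reflect across the boundary to obtain a Lipschitz metric. The direction of a wave of frequency $\mu$ can then be resolved to an angle $\mu^{-1/3}$, a scale familiar from [10]. Waves meeting at a larger angle are estimated by a div-curl argument of the kind used by Planchon and Vega [11] and by Wang and Zhou [19]. An approximate product rule for $\Box$, whose boundary terms are controlled by a Rellich identity, then locates the product relative to the characteristic set.

Section 2 reduces Theorem 1.1 to these two estimates, which are proved in Section 3. Sections 4 and 5 contain the proofs of Theorems 1.2 and 1.3.

## 2. Reductions

We write $\|\cdot\|$ for the space-time $L^2$ norm, $\partial$ for the space-time gradient, and $\nabla$ for the spatial gradient. Integrals over $\mathbb R\times\Omega$ are taken against $dt\,dV_g$. The letters $\lambda,\mu,\nu,d$ denote dyadic numbers $\ge1$.

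We use the joint functional calculus of $A$ and $\tau=D_t$, in which $\Box=A^2-\tau^2$. Put
$$
\Lambda=(1+\tau^2+A^2)^{1/2},\qquad M=(1+\Lambda^{-2}\Box^2)^{1/2}\approx1+\big||\tau|-A\big| .
$$
A function has *type* $(\lambda,d)$ if $\Lambda\approx\lambda$ and $M\approx d$ on its spectrum. Necessarily $d\lesssim\lambda$, and $|\tau|\approx A\approx\lambda$ if $d\ll\lambda$.

For $2\le p\le6$ and $f$ vanishing on $\partial\Omega$ we have $\|f\|_{W^{2,p}}\lesssim\|\Delta_gf\|_p+\|f\|_p$; see [6, Ch. 9]. With the Gagliardo–Nirenberg inequalities, and the Schwarz inequality in $\tau$, this gives for $u$ of type $(\lambda,d)$
$$
\|\partial^ju\|_{L^q_tL^p_x}\lesssim\lambda^{j+\frac32-\frac3p}\,d^{\frac12-\frac1q}\,\|u\|,\qquad q=2,\infty .\tag{2.1}
$$
Here $2\le p\le\infty$ if $j\le1$, and $2\le p\le6$ if $j=2$.

Until the end of Section 3, unless stated otherwise, $u$ and $v$ have norm one and types $(\lambda,1)$ and $(\mu,1)$, with $\mu\le\lambda$ and $\mu$ large. Note that $\Box u$ has the type of $u$ and norm $O(\lambda)$, and similarly for $v$.

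Cover $\overline\Omega$ by coordinate patches with bounded overlap and uniform bounds. In a boundary patch we choose $C^{1,1}$ coordinates in which $\Omega=\{x_3>0\}$ and $g^{13}=g^{23}=0$ on $x_3=0$. To do so, flatten the boundary and replace $x_j$, $j=1,2$, by $x_j-x_3(\varphi_{x_3}*c_j)(x_1,x_2)$. Here $c_j=g^{j3}/g^{33}|_{x_3=0}$, and $\varphi_{x_3}$ is a mollifier at scale $x_3$.

The metric then extends to a Lipschitz metric on $\mathbb R^3$ that is invariant under $x_3\mapsto-x_3$. Each $Q_{\alpha\beta}$ becomes a combination of such forms with Lipschitz coefficients. Put
$$
L=\partial_ig^{ij}\partial_j,\qquad P=\partial_t^2-L,\qquad P_0=\partial_t^2-g^{ij}\partial_i\partial_j .
$$
The operators $P$, $P_0$ and $\Box$ differ by first order operators with bounded coefficients.

Let $\tilde u$ be the odd extension of the product of $u$ with a cutoff to the patch, and define $\tilde v$ likewise. Interior patches need no extension and produce no boundary terms. In the local estimates, $u$ and the test function $w$ enter only through $L^2$ norms of derivatives over the patch. These can be square summed, so we may argue in one patch.

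**Lemma 2.1.** *Let $\lambda^{-1}\le\theta\le1$ and $\kappa=\theta\lambda$. Let $m_\omega(\xi)$ be a family of functions supported in $|\xi|\lesssim\lambda$, whose supports have volume $O(\kappa^3)$ and bounded overlap, and such that $|\partial^\alpha m_\omega|\le C_\alpha\kappa^{-|\alpha|}$. With $W_\kappa(z)=\kappa^3(1+\kappa|z|)^{-4}$, we have pointwise on $\mathbb R^3$*
$$
\sum_\omega|m_\omega(D)f|^2\lesssim W_\kappa*|f|^2,\qquad
\sum_\omega\big|[L,m_\omega(D)]f\big|^2\lesssim\theta^{-2}\,W_\kappa*|\nabla f|^2 .
$$

*Proof.* Let $\sum|c_\omega|^2=1$, and let $K$ be the kernel of $\sum c_\omega m_\omega(D)$. By Plancherel,
$$
\big\|(1+\kappa|z|)^3\big(|K|+\lambda^{-1}|\nabla K|\big)\big\|_{L^2}\lesssim\kappa^{3/2}.
$$
The commutator of $L$ with this operator is $\partial_i\int K(x-y)(g^{ij}(x)-g^{ij}(y))\partial_jf(y)\,dy$, which is dominated by $(|K|+|z||\nabla K|)*|\nabla f|$. Apply the Schwarz inequality and take the supremum over $(c_\omega)$. ∎

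Let $S\in C_0^\infty(\mathbb R^3)$ be radial and equal to $1$ for $|\xi|\le C_0$. Set $U=S(D_x/\lambda)\tilde u$ and $V=S(D_x/\mu)\tilde v$. These functions are odd in $x_3$. By (2.1) and Lemma 2.1 with $\theta=1$,
$$
\|U\|+\lambda^{-1}\|\partial U\|+\lambda^{-1}\|PU\|\lesssim1,\qquad
\big\||V|+\mu^{-1}|\partial V|+\mu^{-1}|PV|\big\|_{L^\infty_tL^2_x}\lesssim1 .\tag{2.2}
$$
If $C_0$ is large, then also
$$
\|\partial^j(\tilde u-U)\|\lesssim\lambda^{j-1},\qquad\|\partial^j(\tilde v-V)\|_{L^\infty_tL^6_x}\lesssim\mu^j,\qquad j\le2 .\tag{2.3}
$$
Indeed, $f=\tilde v-V$ satisfies $\|Pf\|_{L^\infty L^6}\lesssim\mu^2$ by (2.1) and Lemma 2.1. Its frequencies satisfy $|\tau|\lesssim\mu$ and $|\xi|\ge C_0\mu$, so the norms of $\partial_t^2f$ and $f$ are $O(C_0^{-2})$ times that of $\nabla^2f$. They can therefore be absorbed in the elliptic estimate for $L$. The argument for $\tilde u-U$ is the same. From (2.3) we get $\|\partial^j(\tilde v-V)\|_{L^\infty}\lesssim\mu^{j+1/2}$ for $j\le1$.

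Let $\theta_0$ be the dyadic number in $[\mu^{-1/3},2\mu^{-1/3})$, and let $\theta\in[\theta_0,1]$ be dyadic. Consider symbols $a(x,\xi,\eta)$, supported in $x$ where the patch cutoff equals one, such that
$$
|\partial_x^\beta\partial^\alpha_{\xi,\eta}a|\le C_\alpha\theta^{-|\alpha|}\quad(|\beta|\le1),\qquad
\operatorname{supp}a\subset\{|\xi|+|\eta|\le C_1,\ \theta/2\le|\xi-\eta|\le C_1\theta\}.
$$
The lower bound on $|\xi-\eta|$ is dropped when $\theta=\theta_0$. An *operator of angle* $\theta$ is a sum over the patches of expressions
$$
B(u,v)=(2\pi)^{-8}\int e^{it(\tau+\sigma)+ix\cdot(\xi+\eta)}\,a\Big(x,\frac\xi\tau,\frac\eta\sigma\Big)\,\widehat U(\tau,\xi)\,\widehat V(\sigma,\eta)\,d\tau\,d\xi\,d\sigma\,d\eta .
$$
We write $B^\sharp$ for the operator of angle $\theta$ with symbol $\theta^{-2}|\xi-\eta|_g^2\,a$. If $\theta>\theta_0$, every operator of angle $\theta$ has this form. For $w\in H^2(\mathbb R\times\Omega)$ vanishing on the boundary, put
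$$
[w]=\lambda\|w\|+\|\partial w\|+\|\Box w\|^{1/2}\|\partial w\|^{1/2}.
$$

**Theorem 2.2.** *Let $B$ have angle $\theta$, and suppose that the time frequencies of $v$ lie in an interval of length $\gamma\mu$, with $\gamma\lesssim1$. Then*
$$
\|B(u,v)\|\lesssim(1+\gamma/\theta)^{1/2}\mu,\tag{2.4}
$$
$$
\Big|\int B(u,v)\,\Box w-\theta^2\int B^\sharp(\partial_tu,\partial_tv)\,w\Big|\lesssim(\theta+\gamma)^{1/2}\mu^{3/2}\,[w].\tag{2.5}
$$

We defer the proof to Section 3 and first draw the consequences.

**Proposition 2.3.** *There are operators $B_\theta$ of angle $\theta$ such that $\|uv-\sum_\theta B_\theta(u,v)\|\lesssim\mu^{1/2}$. Moreover, for $|\alpha|\le1$,*
$$
\partial^\alpha Q(u,v)=\lambda^{1+|\alpha|}\mu^2(Z+R),\qquad\|Z\|\lesssim1,\qquad\|R\|\lesssim\mu^{-1/2},
$$
*where*
$$
\|1_{|\Box|\le\lambda d}\,Z\|\lesssim(d/\mu)^{1/6}\quad(1\le d\le\mu),\qquad
\|1_{|\Box|\ge\lambda d}\,Z\|\lesssim(\mu/d)^{1/2}\quad(\mu\le d\le\lambda).\tag{2.6}
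$$

For bounded $\mu$ the proposition holds with $B_\theta=0$ and $Z=0$, by (2.1).

*Proof.* By (2.1) and (2.3), replacing $\tilde u,\tilde v$ by $U,V$ changes the product by $O(\mu^{1/2})$ in $L^2$, and changes $\partial^\alpha Q$ by $O(\lambda^{1+|\alpha|}\mu^{3/2})$. Here the terms with two derivatives on the second factor are estimated in $L^2L^3\times L^\infty L^6$, and the others in $L^2\times L^\infty$. Terms in which $\partial^\alpha$ falls on a coefficient obey the same bound. A dyadic partition of unity in $|\xi-\eta|$ now gives the first assertion.

Let $N$ be the bilinear operator with symbol $-\tau\sigma|\xi/\tau-\eta/\sigma|_g^2$. Expanding the square gives
$$
2Q_0(U,V)=N(U,V)+\partial_t^{-1}P_0U\cdot\partial_tV+\partial_tU\cdot\partial_t^{-1}P_0V.\tag{2.7}
$$
The last two terms are $O(\lambda\mu^{3/2})$ in $L^2$, by Lemma 2.1 with $\theta=1$. The same holds, with an extra factor $\lambda$, if $U$ or $V$ is replaced by one of its derivatives.

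The symbols of $N$ and of $Q_{\alpha\beta}$ have the form $\tau\sigma\,q(x,\xi/\tau,\eta/\sigma)$, where $q$ is a polynomial vanishing on the diagonal. We thus obtain the decomposition, with $Z$ a sum of boundedly many terms
$$
\mu^{-1}\sum_\theta\theta\,B_\theta(u^*,v^*),\qquad u^*=\lambda^{-j}\partial_t^ju,\quad v^*=\mu^{-k}\partial_t^kv,
$$
for new operators $B_\theta$ of angle $\theta$. By (2.4) the term of angle $\theta$ has norm $O(\theta^{1/2})$, so $\|Z\|\lesssim1$.

To prove (2.6), pair $Z$ with a function $w$ of norm one, whose time frequencies we may take to be $O(\lambda)$. If $|\Box|\le\lambda d$ on the spectrum of $w$, then $[w]\lesssim\lambda d^{1/2}$. The angles $\theta\le2(d/\mu)^{1/3}$ contribute $O((d/\mu)^{1/6})$. For larger $\theta$, write $B_\theta=\tilde B^\sharp$ and apply (2.5) and (2.4) to $\tilde B(\partial_t^{-1}u^*,\partial_t^{-1}v^*)$. This bounds the contribution of $\theta$ by
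$$
\theta^{-3/2}(d/\mu)+\theta^{-1}(d/\mu)^{1/2},
$$
and the sum is again $O((d/\mu)^{1/6})$.

If instead $|\Box|\ge\lambda d$ on the spectrum of $w$, write $w=\Box w'$. Then $\|w'\|\le(\lambda d)^{-1}$ and $[w']\lesssim d^{-1/2}$. By (2.5) and (2.4), the contribution of $\theta$ is $O(\theta^{5/2}\mu/d+\theta(\mu/d)^{1/2})$. ∎

*Proof of Theorem 1.1.* Let $u,v$ now be solutions of the homogeneous problem. Choose a Schwartz function $\psi(t)$ with $\psi\ge1$ on $[0,1]$ and $\widehat\psi$ supported in $[-1,1]$. In each term of $Q(\psi u,\psi v)-\psi^2Q(u,v)$, either $u$ or $v$ is undifferentiated, so these terms satisfy (1.1) by Sobolev embedding.

Decompose $\psi u=\sum u_\lambda$, with $u_\lambda$ of type $(\lambda,1)$ and $\sum\lambda^{2s}\|u_\lambda\|^2\lesssim\|u[0]\|^2_{\mathcal H^s}$, and do the same for $v$. Fix $\lambda$, and let $Z_\mu$ be the term $Z$ given by Proposition 2.3 for the normalized pair $u_\lambda,v_\mu$. For $\mu'\le\mu\le\lambda$, splitting at $d\approx(\mu\mu')^{1/2}$ in (2.6) gives $|\langle Z_\mu,Z_{\mu'}\rangle|\lesssim(\mu'/\mu)^{1/12}$. The remainders are absolutely summable, so
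$$
\Big\|\sum_{\mu\ll\lambda}\partial^\alpha Q(u_\lambda,v_\mu)\Big\|\lesssim\lambda^{1+|\alpha|}\|u_\lambda\|\,\|v[0]\|_{\mathcal H^2}.
$$
These sums have time frequency $\approx\lambda$, so they are almost orthogonal in $\lambda$. The terms with $\mu\approx\lambda$ are summed by the Schwarz inequality. The terms with $\mu\gg\lambda$ follow by symmetry when $|\alpha|=1$. When $\alpha=0$ they are bounded by $(\lambda/\mu)\cdot\lambda\|u_\lambda\|\cdot\mu^2\|v_\mu\|$, and Schur's test applies. ∎

## 3. Bilinear Estimates at a Fixed Angle

In this section we prove Theorem 2.2. Let $\epsilon>0$ be a small constant, to be fixed in Lemma 3.1.

Split $v$ into $O(1+\gamma/\theta)$ orthogonal pieces with time frequencies in intervals of length $\epsilon\theta\mu$. By the Schwarz inequality it suffices to treat one piece, with $\gamma=\epsilon\theta$. Next split $u$ and $w$ into time frequency intervals of length $\epsilon\theta\lambda$. The operator $B$ commutes with time translations, and $\sum_I[w_I]^2\lesssim[w]^2$. By orthogonality we may therefore assume that
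$$
|\tau-\tau_0|\le\epsilon\theta\lambda\ \text{ on }\operatorname{supp}\widehat U,\qquad|\sigma-\sigma_0|\le\epsilon\theta\mu\ \text{ on }\operatorname{supp}\widehat V,
$$
where $|\tau_0|\approx\lambda$ and $|\sigma_0|\approx\mu$.

Take partitions of unity subordinate to the balls $|\xi-\tau_0\omega|\le\epsilon\theta\lambda$ and $|\eta-\sigma_0\omega'|\le\epsilon\theta\mu$, where $\omega,\omega'$ run over a lattice of spacing $\approx\epsilon\theta$. On each pair of balls, expand the symbol in a Fourier series in $(\tau,\xi,\sigma,\eta)$. The coefficients decrease rapidly in the Lipschitz norm in $x$. The exponentials in $\tau,\sigma$ act as time translations, and those in $\xi,\eta$ can be absorbed in the cutoffs at polynomial cost. We may thus assume that
$$
B(u,v)=\sum_{\omega\sim\omega'}c_{\omega\omega'}(x)\,U_\omega V_{\omega'},\qquad U_\omega=m_\omega(D_x)U,\quad V_{\omega'}=m'_{\omega'}(D_x)V,
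$$
with $\|c_{\omega\omega'}\|_{W^{1,\infty}}\lesssim1$. Each index has boundedly many partners, and $|\omega-\omega'|\approx\theta$ unless $\theta=\theta_0$. By (2.2) and Lemma 2.1,
$$
\begin{aligned}
&\sum_\omega\big(\|U_\omega\|^2+\lambda^{-2}\|\partial U_\omega\|^2+\theta^2\lambda^{-2}\|PU_\omega\|^2\big)\lesssim1,\\
&\sum_{\omega'}\big(|V_{\omega'}|^2+\mu^{-2}|\partial V_{\omega'}|^2+\theta^2\mu^{-2}|PV_{\omega'}|^2\big)\lesssim(\theta\mu)^3\quad\text{pointwise}.
\end{aligned}\tag{3.1}
$$
In particular $\|B(u,v)\|\lesssim(\theta\mu)^{3/2}$, which is (2.4) when $\theta=\theta_0$. For larger angles we use transversality.

**Lemma 3.1.** *Let $\tilde g$ be a Lipschitz cometric on $\mathbb R^3$ within $C\epsilon\theta$ of a constant cometric $g_0$, and let $\tilde P=\partial_t^2-\partial_i\tilde g^{ij}\partial_j$. Suppose that $f,h\in L^2(\mathbb R^{1+3})$ have Fourier supports in the balls of radii $C\epsilon\theta\lambda$ and $C\epsilon\theta\mu$ about $\tau_0(1,\omega)$ and $\sigma_0(1,\omega')$. Suppose also that $|\omega|+|\omega'|\le C$ and $|\omega-\omega'|\approx\theta$. If $\epsilon$ is small enough, then*
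$$
\|fh\|^2\lesssim\theta\mu\lambda^{-1}\,\|f\|\,\|\tilde Pf\|\,\|h\|\,\|\tilde Ph\| .
$$

*Proof.* Let $e$ be the unit vector in the direction of $g_0(\omega-\omega')$, and write $x=ye+x^\perp$. Put $\kappa=\epsilon\theta\mu$ and $W(t,y)=\kappa^2(1+\kappa|(t,y)|)^{-3}$. For a function $G$ on $\mathbb R^{1+3}$, let $G^\flat=W*\int G\,dx^\perp$. Set $F=(|f|^2)^\flat$ and $H=(|h|^2)^\flat$.

The current
$$
J=\tau_0^{-1}\operatorname{Im}\big(\bar f\,\partial_tf,\ -\bar f\,\tilde g\nabla f\big)
$$
has space-time divergence $\tau_0^{-1}\operatorname{Im}(\bar f\tilde Pf)$. We have $\partial f=i\tau_0(1,\omega)f+\epsilon\theta\lambda\,K*f$, where $K$ is an $L^1$-normalized Schwartz kernel at scale $(\epsilon\theta\lambda)^{-1}\le\kappa^{-1}$. Since $W$ varies slowly at scale $\kappa^{-1}$, the Schwarz inequality gives $(|K*f|^2)^\flat\le CF$, with $C$ independent of $\epsilon$.

Let $a=(a^0,a^1)$ be obtained by applying $\flat$ to the $t$ and $y$ components of $J$. Then
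$$
a=\big((1,-e\cdot g_0\omega)+O(\epsilon\theta)\big)F,\qquad\|\operatorname{div}a\|_{L^1}\lesssim\lambda^{-1}\|f\|\,\|\tilde Pf\| .
$$
The field $b$ formed in the same way from $h$ satisfies the analogous statements. For small $\epsilon$ we therefore have $a^0,b^0\ge0$ and $a^0b^1-a^1b^0\gtrsim\theta FH$.

For each $t$ we have $\int a^0\,dy\le\|\operatorname{div}a\|_{L^1}$, and likewise for $b$. Differentiating $\iint_{y<y'}a^0(t,y)\,b^0(t,y')\,dy\,dy'$ in $t$ and integrating over $\mathbb R$ gives
$$
\int(a^0b^1-a^1b^0)\,dt\,dy\le2\,\|\operatorname{div}a\|_{L^1}\|\operatorname{div}b\|_{L^1}.
$$
Finally, the Fourier support of $h$ gives $|h|^2\lesssim\kappa^4(1+\kappa|\cdot|)^{-5}*|h|^2\lesssim\kappa^2H$. Since $H\lesssim W*H$, we get $\|fh\|^2\lesssim\kappa^2\int FH$, and the lemma follows. ∎

*Proof of (2.4).* Let $\theta>\theta_0$. Tile space-time by boxes $I\times R$, where $I=[t_I,t_I+\theta]$ and $R$ is a cube of side $\epsilon\theta$. Let $\chi=\psi((t-t_I)/\theta)\,\chi_R(x)$, with $\psi$ as in Section 2, and with $\chi_R$ a bump function equal to $1$ on $2R$ and supported in $3R$. Put
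$$
f_\omega=m_\omega(D_x)(\chi U),\qquad h_{\omega'}=m'_{\omega'}(D_x)(\chi V).
$$
Since $\theta^2\mu\ge\mu^{1/3}$, the kernels of the multipliers are negligible at distance $\epsilon\theta$. Thus, on $I\times R$ and for every $n$,
$$
|\psi U_\omega-f_\omega|\lesssim\mu^{-n}\,W_{\theta\lambda}*|U|,\qquad|\psi V_{\omega'}-h_{\omega'}|\lesssim\mu^{-n},
$$
where $\psi$ stands for $\psi((t-t_I)/\theta)$. There are $O(\mu)$ indices $\omega$, so these errors contribute $O(1)$ to $\|B(u,v)\|$.

Let $\tilde g$ be the composition of $(g^{ij})$ with the nearest point projection onto $3R$. Then $\tilde P(\chi U)=P(\chi U)$, and similarly for $V$. Define
$$
E_{I,R}=\int_{\mathbb R\times3R}\Big(1+\frac{|t-t_I|}\theta\Big)^{-2}\big(|U|^2+\lambda^{-2}|\partial U|^2+\lambda^{-2}|PU|^2\big).
$$
By (2.2) we have $\sum_{I,R}E_{I,R}\lesssim1$, while the corresponding quantity for $V$ is $O(\theta)$ for every box. A derivative of $\chi$ costs $\theta^{-1}$, so Lemma 2.1 for $\tilde g$ yields
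$$
\sum_\omega\|f_\omega\|\,\|\tilde Pf_\omega\|\lesssim\theta^{-1}\lambda\,E_{I,R},\qquad\sum_{\omega'}\|h_{\omega'}\|\,\|\tilde Ph_{\omega'}\|\lesssim\mu .
$$
The factor $\psi$ enlarges the time frequency supports by only $\theta^{-1}\le\epsilon\theta\mu$, so Lemma 3.1 applies. With the Schwarz inequality it gives
$$
\Big(\sum_{\omega\sim\omega'}\|f_\omega h_{\omega'}\|\Big)^2\lesssim\mu^2E_{I,R}.
$$
Summing over the boxes proves (2.4). ∎

*Proof of (2.5).* We absorb the Riemannian density in $c=c_{\omega\omega'}$, cut off $w$ to the patch, and replace $\Box$ by $P$. By (3.1) this costs $O((\theta\mu)^{3/2}[w])$. For $z=U_\omega V_{\omega'}$, Green's formula gives
$$
\int_{x_3>0}cz\,Pw=\int_{x_3>0}cw\,Pz+\int_{x_3>0}g^{ij}\partial_ic\,(z\,\partial_jw-w\,\partial_jz)+\int_{x_3=0}cz\,g^{33}\partial_3w .
$$
By (3.1), the middle terms sum to $O((\theta\mu)^{3/2}[w])$.

In the first term we write $Pz=V_{\omega'}PU_\omega+U_\omega PV_{\omega'}+2Q_0(U_\omega,V_{\omega'})$ and apply (2.7). The sum of the terms $cN(U_\omega,V_{\omega'})$ is $\theta^2B^\sharp(\partial_tu,\partial_tv)$. The operators $\partial_t^{\pm1}$ act on $U$ and $V$ by convolution in $t$ with kernels of $L^1$ norm $O(\lambda^{\pm1})$ and $O(\mu^{\pm1})$. By (3.1), the remaining terms therefore sum to $O(\theta^{-1}\lambda(\theta\mu)^{3/2})$ in $L^2$, as required.

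For the boundary term, we integrate $PG\,\partial_3\bar G$ over $x_3>0$ to get the Rellich inequality
$$
\|\partial_3G\|^2_{L^2(x_3=0)}\lesssim\|PG\|\,\|\partial_3G\|+\|\partial G\|^2\qquad\text{if }G|_{x_3=0}=0.\tag{3.2}
$$
Hence $\|\partial_3w\|_{L^2(x_3=0)}\lesssim[w]$. In view of (3.1), it remains to show that
$$
\sum_\omega\|U_\omega\|^2_{L^2(x_3=0)}\lesssim\theta^{-2}.\tag{3.3}
$$

Write the part of $m_\omega$ that is odd in $\xi_3$ as $i\xi_3\,n_\omega(\xi)$, and let $G_\omega=n_\omega(D_x)U$. Since $U$ is odd in $x_3$, so is $G_\omega$, and $U_\omega=\partial_3G_\omega$ on $x_3=0$. Lemma 2.1 applies to the families $\theta\lambda\,n_\omega$ and $\xi_3n_\omega$, and gives
$$
\sum\|PG_\omega\|^2\lesssim\theta^{-4},\qquad\sum\|\partial_3G_\omega\|^2\lesssim1,\qquad\sum\|\partial G_\omega\|^2\lesssim\theta^{-2}.
$$
Now (3.2) implies (3.3), and Theorem 2.2 is proved. ∎

## 4. Local Existence

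We first extend the estimates to functions of arbitrary type. In the next two lemmas all functions have norm one.

**Lemma 4.1.** *Let $u,v,w$ have types $(\lambda,d_1)$, $(\mu,d_2)$, $(\nu,d_3)$, with $\mu\le\lambda$. Then*
$$
\|\nabla^jQ(u,v)\|\lesssim\lambda^{1+j}\mu^2(d_1d_2)^{1/2},\qquad j=0,1,\tag{4.1}
$$
*and, if $\nu\lesssim\lambda$,*
$$
\Big|\int Q(u,v)\,w\Big|\lesssim\lambda\mu^{11/6}(d_1d_2)^{1/2}(d_1+d_2+d_3)^{1/6}.\tag{4.2}
$$

*Proof.* By (2.1), the left side of (4.1) is $O(\lambda^{1+j}\mu^{5/2}\min(d_1,d_2)^{1/2})$. This proves both estimates if $d_1+d_2\gtrsim\mu$.

Otherwise, split according to the sign of $\tau$, and cut $|\tau|-A$ into unit intervals. This gives
$$
u=\sum_{|k|\lesssim d_1}e^{ikt}u_k,\qquad u_k\text{ of type }(\lambda,1),\qquad\sum\|u_k\|\lesssim d_1^{1/2},\tag{4.3}
$$
and similarly for $v$. When $\partial_t$ falls on the exponentials, it produces a function of the type of $u$ with norm $O(d_1)$, or of the type of $v$ with norm $O(d_2)$. By (2.1), these terms contribute $O(\lambda^{1+j}\mu^{3/2}(d_1d_2)^{1/2}(d_1+d_2)^{1/2})$, which is acceptable.

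To the other terms we apply Proposition 2.3. For (4.2), note that $|\Box|\lesssim\lambda(d_1+d_2+d_3)$ on the spectrum of $e^{i(k+k')t}w$. ∎

**Lemma 4.2.** *If $u_i$ has type $(\lambda_i,d_i)$ for $i=1,2,3$, then for each $i$ and every $\varepsilon>0$,*
$$
\lambda_id_i\Big|\int u_1u_2u_3\Big|\lesssim\lambda_{\max}\,\lambda_{\min}^{3/2+\varepsilon}\,(d_1d_2d_3)^{1/2}.\tag{4.4}
$$

*Proof.* By (2.1) and Hölder's inequality,
$$
\Big|\int u_1u_2u_3\Big|\lesssim\lambda_{\min}^{3/2}\,d_{\min}^{1/2}.\tag{4.5}
$$
This suffices unless $d_i$ is much larger than the other two. In that case rename the functions $u,v,w$, with $w=u_i$, of types $(\lambda,d_1)$, $(\mu,d_2)$, $(\nu,d)$, where $\mu\le\lambda$ and $d\gg d_1+d_2$. Write $w=\Box w'$, so that $\|w'\|\approx(\nu d)^{-1}$.

If $d\ge\mu$, then $\lambda_{\min}\approx\mu$. By (4.1) and (2.1),
$$
\|\Box(uv)\|=\|2Q_0(u,v)+v\Box u+u\Box v\|\lesssim\lambda\mu^{3/2}(d_1d_2d)^{1/2},
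$$
which gives (4.4).

Suppose that $d<\mu$. Comparing time frequencies, we see that the integral vanishes unless $\nu\approx\lambda$ or $\nu\ll\lambda\approx\mu$. Put $n=\min(\mu,\nu)$ and $\gamma=n/\mu\approx\nu/\lambda$, and note that $d\lesssim n$. The exponentials in (4.3) do not change the type of $w$. It therefore suffices to show, when $d_1=d_2=1$, that
$$
\Big|\int uvw\Big|\lesssim n^\varepsilon\,\mu\,(n/d)^{1/2}.
$$
If $n\le\mu^{2/3}$ this follows from (4.5), so we may allow a loss of $\log\mu$. We may also assume that the time frequencies of $v$ lie in an interval of length $O(n)$. Indeed, if $\nu\ll\mu$ we split $u$ and $v$ into intervals of length $\nu$, and each piece of $u$ meets only boundedly many pieces of $v$.

Now use the decomposition of $uv$ in Proposition 2.3. The remainder is harmless, and the terms with $\theta\ge d/\mu$ are $O(\mu(n/d)^{1/2})$ by (2.4). For $\theta<d/\mu$ we use (2.5) and (2.4), with $[w']\lesssim(\gamma d)^{-1}+d^{-1/2}$, to get
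$$
\Big|\int B_\theta(u,v)\,\Box w'\Big|\lesssim\mu\,(n/d)^{1/2}\Big(\theta^{3/2}\gamma^{-1}(\mu/d)^{1/2}+\gamma^{-1}d^{-1/2}+1\Big).
$$
The first term in parentheses is bounded because $\theta<d/\mu\lesssim\gamma$. The second is $O(\mu d^{-3/2})$, which is bounded because $d>\theta_0\mu\ge\mu^{2/3}$. Summing over $\theta$ completes the proof. ∎

We now iterate in spaces of the kind used in [9] and [13]. Let $\|u\|_{X^{s,b}}=\|\Lambda^sM^bu\|$, fix
$$
\tfrac12<b<b'<\min\big(s-1,\ \tfrac52-s\big),
$$
and set $\mathcal N=X^{s-1,b'-1}$. In case (a) of Theorem 1.2, let $\mathcal X=X^{s,b}$. In case (b), take $b$ close to $5/2-s$, let $p=18/5$, and let $\mathcal X$ have the norm
$$
\|u\|_{X^{s,b}}+\|\Box u\|_{L^2_tL^p_x}.
$$
If $u\in X^{s,b}$, then $u$ is bounded and $u[\cdot]\in C(\mathbb R;\mathcal H^s)$. Below we decompose functions into types by smooth dyadic cutoffs in $\Lambda$ and $M$.

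**Proposition 4.3.** *For the null forms allowed in each case of Theorem 1.2,*
$$
\|Q(u,v)\|_{\mathcal N}\lesssim\|u\|_{\mathcal X}\|v\|_{\mathcal X}.
$$
*In case (b) we also have $\|Q(u,v)\|_{L^2L^p}\lesssim\|u\|_{X^{s,b}}\|v\|_{X^{s,b}}$.*

*Proof.* By (4.1), dyadic pieces satisfy
$$
\|Q(u,v)\|_{L^2H^r}\lesssim\lambda^{1+r}\mu^2(d_1d_2)^{1/2},\qquad0\le r\le1.\tag{4.6}
$$
If $s>11/6$, these bounds can be summed for $r=2/3$. Since $H^{2/3}\subset L^p$, this proves the second assertion.

For the first we argue by duality. With $u,v,w$ as in Lemma 4.1 and $I=|\int Q(u,v)w|$, we must sum
$$
(\nu/\lambda)^{s-1}\,\Theta,\qquad\Theta=\lambda^{-1}\mu^{-s}(d_1d_2)^{-b}d_3^{b'-1}\,I,
$$
against square summable coefficients.

If $\nu\gg\lambda$, only the part of $w$ with $A\approx d_3\approx\nu$ contributes. Choose $s+b'-2<r<1/2$, so that $H^r$ is the domain of $A^r$. Then (4.6) bounds the summand by
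$$
(\lambda/\nu)^{r-(s+b'-2)}\,\lambda^{b'-1}\mu^{2-s}(d_1d_2)^{1/2-b},
$$
which is summable because $s>1+b'$.

If $\nu\lesssim\lambda$, Schur's test handles the sum over $\lambda$ and $\nu$. It then suffices to bound $\Theta$ by a quantity that is independent of $\lambda,\nu$ and summable in the other parameters. For $d_3\ge\mu$, and for bounded $\mu$, (4.1) gives such a bound, namely $\mu^{2-s}d_3^{b'-1}(d_1d_2)^{1/2-b}$. So let $d_3<\mu$, with $\mu$ large.

For $Q_0$ we use the identity $2\int Q_0(u,v)w=\int(uv\,\Box w-vw\,\Box u-uw\,\Box v)$ and (4.4). This gives the summable bound
$$
\Theta\lesssim\mu^{3/2+\varepsilon-s}\,d_3^{b'-1/2}(d_1d_2)^{1/2-b}.
$$

For $Q_{\alpha\beta}$ we have $s>11/6$ and $b'<2/3$. Let $\delta>0$ be a small absolute constant. There are three cases.

*Case 1: $d_2\ge\mu^{1-\delta}$.* Here we use the second part of the norm of $\mathcal X$. The piece $v_{\mu,d_2}$ of the original function $v$ equals $\mu^{-2}m(D_t/\mu,A/\mu)\Box v$, where $m$ has bounded support and $\|m\|_{C^k}\lesssim\mu^{\delta(k+1)}$.

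The Dirichlet heat kernel satisfies Gaussian upper bounds. Hence, by [2], for $m_1$ of bounded support and some fixed $k$, the operator $m_1(A/\mu)$ has norm $O(\|m_1\|_{C^k})$ on $L^p$. Writing $m$ as a Fourier integral in its first variable, we obtain bounds on $L^2L^p$ for $m(D_t/\mu,A/\mu)$, and for its products with powers of $D_t/\mu$ and $A^2/\mu^2$. Elliptic regularity and the Gagliardo–Nirenberg inequality then give
$$
\|\partial v_{\mu,d_2}\|_{L^2L^\infty}\lesssim\mu^{3/p-1+C\delta}\|\Box v\|_{L^2L^p}\le\mu^{-1/12}\|v\|_{\mathcal X}.
$$
Since $\|\partial u\|_{L^\infty L^2}\lesssim\lambda d_1^{1/2}$, we may replace $\Theta$ by $\mu^{-1/12}d_1^{1/2-b}d_3^{b'-1}$, which is summable.

*Case 2: $d_1\ge\mu^{1-\delta}$.* The expression $Q_{\alpha\beta}(u,v)w+Q_{\alpha\beta}(w,v)u$ is the divergence of a field that vanishes on the boundary. Hence, by (4.1) and (2.1),
$$
I\lesssim\|Q_{\alpha\beta}(w,v)\|+\|w\,\partial v\|\lesssim\lambda\mu^2(d_2d_3)^{1/2}.
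$$
Thus $\Theta\lesssim\mu^{2-s}d_3^{b'-1/2}d_1^{-b}\le\mu^{1/3}d_1^{-1/2}$, which is summable.

*Case 3: $d_1,d_2<\mu^{1-\delta}$.* By (4.2),
$$
\Theta\lesssim\mu^{\frac{11}6-s+(1-\delta)(\frac23-b)}=\mu^{\frac52-s-b-\delta(\frac23-b)}.
$$
Since $2/3-b>s-11/6$, the exponent is negative for $b$ close to $5/2-s$. There are $O(\log^3\mu)$ choices of the $d_i$, so the sum converges. ∎

Let $\mathcal M$ be the Banach algebra of bounded functions that act boundedly on $\mathcal N$ by multiplication.

**Proposition 4.4.** *We have $W^{1,\infty}(\mathbb R\times\Omega)\subset\mathcal M$, and $X^{s_0,b}\subset\mathcal M$ for $s_0<s$ close to $s$. If $\Gamma$ is smooth, the map $u\mapsto\Gamma(u)$ is bounded and Lipschitz from bounded subsets of $X^{s,b}$ to $\mathcal M$.*

*Proof.* Put $\sigma=s-1\in(\frac12,1)$ and $\beta=1-b'\in(0,\frac12)$. Let $G$ and $w$ have norm one and types $(\lambda_1,d_1)$ and $(\lambda_2,d_2)$. For a multiplier $f$, put $I=|\int fGw|$. We must sum $(\lambda_2/\lambda_1)^\sigma(d_1/d_2)^\beta I$ against square summable coefficients. Let $\rho=\min(\lambda_1/\lambda_2,\lambda_2/\lambda_1)$.

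Suppose first that $\|f\|_{W^{1,\infty}}\le1$. Write whichever of $G,w$ has the higher frequency as $\Lambda^2$ of another function, and integrate by parts once. This gives $I\lesssim\rho$, which suffices if $d_1\lesssim d_2$.

If $d_1\gg d_2$ and $\lambda_2\lesssim\lambda_1$, write $G=\Box G'$ and use
$$
\Big|\int fw\,\Box G'-\int fG'\,\Box w\Big|\lesssim\|\partial G'\|\,\|w\|+\|G'\|\,\|\partial w\|
$$
to get $I\lesssim d_2/d_1$. If $d_1\gg d_2$ and $\lambda_2\gg\lambda_1$, only time frequencies of $f$ of size $\lambda_2$ contribute, so $I\lesssim\lambda_2^{-1}$. Both bounds suffice, the last because $\beta<\sigma<1$.

Next let $f$ have norm one and type $(\lambda_0,d_0)$. The summand now carries the extra factor $\lambda_0^{-s_0}d_0^{-b}$. From (4.5), together with the same integration by parts when $\lambda_0\le\max(\lambda_1,\lambda_2)$, we get
$$
I\lesssim\lambda_0^{3/2}\,\rho\,\min(d_0,d_1,d_2)^{1/2}.
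$$
This suffices if $d_1\lesssim d_0+d_2$.

If $d_1\gg d_0+d_2$, then $I=0$ unless $\lambda_2\lesssim\lambda_0+\lambda_1$. By (4.4), the summand is at most
$$
d_0^{1/2-b}(d_2/d_1)^{1/2-\beta}\cdot\lambda_0^{-s_0}\,\frac{\lambda_{\max}}{\lambda_1}\,\lambda_{\min}^{3/2+\varepsilon}\,(\lambda_2/\lambda_1)^\sigma .
$$
This suffices if $\lambda_1\gtrsim\lambda_0$. If $\lambda_0^{1/2}\le\lambda_1\ll\lambda_0$, it is $O(\lambda_0^{s-s_0}\lambda_1^{3/2+\varepsilon-s})$, which is bounded by a negative power of $\lambda_0$ when $s_0$ is close to $s$. If $\lambda_1<\lambda_0^{1/2}$, we use (4.5) and $d_1\lesssim\lambda_1$ instead, and bound the summand by $\lambda_1^{2-\sigma}\lambda_0^{\sigma-s_0}\le\lambda_0^{3/2-s_0}$. This proves both inclusions.

Finally, let $u$ be real (taking real and imaginary parts if necessary), with $\|u\|_{X^{s,b}}\le R$. Split $u=u'+u''$, where $u'=1_{\Lambda\le K}u$. Then $\|u'\|_{W^{1,\infty}}\lesssim KR$ and $\|u''\|_{\mathcal M}\lesssim K^{s_0-s}R$, so
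$$
\|e^{i\zeta\cdot u}\|_{\mathcal M}\lesssim(1+|\zeta|KR)\exp\big(C|\zeta|K^{s_0-s}R\big).
$$
The choice $K=(1+|\zeta|R)^{1/(s-s_0)}$ gives a polynomial bound in $\zeta$. Since $u$ is bounded we may assume that $\Gamma\in C_0^\infty$, and Fourier inversion bounds $\Gamma(u)$ in $\mathcal M$. Applying this to $\nabla\Gamma$ along line segments gives the Lipschitz bound. ∎

*Proof of Theorem 1.2.* Let $\chi\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put $\chi_T(t)=\chi(t/T)$. We have the usual energy inequality
$$
\|\chi u\|_{X^{s,b}}\lesssim\|u[0]\|_{\mathcal H^s}+\|\Box u\|_{X^{s-1,b-1}}.\tag{4.7}
$$
By the spectral theorem this is a statement about an ordinary differential equation for each value of $A$. One divides by $\Box$ where $M\ge2$, and uses Duhamel's formula for the rest.

We also claim that, for some $\delta_1>0$ and all $T\le1$,
$$
\|\chi_TG\|_{X^{s-1,b-1}}\lesssim T^{\delta_1}\|G\|_{\mathcal N}.\tag{4.8}
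$$
Fix $A$. The function $\Lambda^{2s-2}M^{2b'-2}$ of $\tau$ is a Muckenhoupt $A_2$ weight, uniformly in $A$. Indeed, on intervals shorter than $1+A$ it is comparable to a multiple of $M^{2b'-2}$, and $-1<2b'-2<0$. On longer intervals its averages, and those of its reciprocal, are comparable to those of $\Lambda^{\pm2(s+b'-2)}$, and $0<2(s+b'-2)<1$.

Since $\widehat{\chi_TG}$ is dominated by the maximal function of $\widehat G$, it follows that $\|\chi_TG\|_{\mathcal N}\lesssim\|G\|_{\mathcal N}$. For $K\le T^{-1}$, the region $M\ge K$ therefore contributes $O(K^{b-b'}\|G\|_{\mathcal N})$ to (4.8). On $M\le K$, the identity $\chi_TG=\chi_{2T}\chi_TG$ and the Schwarz inequality give
$$
|\widehat{\chi_TG}(\tau)|\lesssim(1+A)^{1-s}\,T^{b'-1/2}\,\|\Lambda^{s-1}M^{b'-1}\widehat G\|_{L^2_\tau},
$$
so this region contributes $O(K^{s-1/2}T^{b'-1/2}\|G\|_{\mathcal N})$. Taking $K$ to be a small power of $T^{-1}$ proves (4.8).

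Let $\Phi u$ be $\chi$ times the solution with the given data and forcing term $\chi_TF(u)$. In case (a), the estimates (4.7), (4.8) and Propositions 4.3 and 4.4 show that $\Phi$ is a contraction of the ball of radius $CR$ in $\mathcal X$, for small $T$.

In case (b), we give $\mathcal X$ the equivalent norm $\|u\|_{X^{s,b}}+\eta\|\Box u\|_{L^2L^p}$. Since $H^{s-1}\subset L^p$, the terms of $\Box\Phi u$ containing derivatives of $\chi$ are controlled by (4.7), applied with a wider cutoff. The second part of Proposition 4.3 controls $F(u)$ in $L^2L^p$ by the $X^{s,b}$ norm alone. Thus, on the ball of radius $CR$, the map $\Phi$ has Lipschitz constant at most $C_R(T^{\delta_1}\eta^{-2}+\eta)$. We choose $\eta$ small and then $T$ small.

The fixed point solves (1.2) on $[0,T]$. Lipschitz dependence on the data follows from the same inequalities. So does uniqueness, on applying them in the restriction norms over successive short intervals. ∎

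## 5. Counterexamples

We now prove Theorem 1.3. The examples are related to the whispering gallery constructions of Ivanovici [7] and the wave guides of Smith and Sogge [14]. In both, a low frequency wave resonates with a ray of much higher frequency.

For $s>3/2$ we have $Q_{0k}(u,v)\in L^\infty L^{3/2}\subset L^\infty H^{-1}$. Hence $z$ is given by Duhamel's formula, and $\sup_{0\le t\le T}\|z[t]\|_{\mathcal H^s}$ is lower semicontinuous in the data. If Theorem 1.3 failed, Baire's theorem and bilinearity would give $0<T\le1/4$ and $C$ such that
$$
\sup_{0\le t\le T}\|z[t]\|_{\mathcal H^s}\le C\,\|u[0]\|_{\mathcal H^s}\|v[0]\|_{\mathcal H^s}.\tag{5.1}
$$

**Lemma 5.1.** *Assume (5.1). Let $x(t)$, $0\le t\le T$, be a unit speed geodesic starting in $\Omega$, with finitely many transversal reflections, near which $g$ and $\partial\Omega$ are smooth. Suppose that $\dot x(t)$ is orthogonal to $\partial_k$ for all $t$. Then, for $v\in C^1([0,T]\times\overline\Omega)$ vanishing on the boundary,*
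$$
\Big|\int_0^T\partial_kv(t,x(t))\,dt\Big|\le C\big(\|v[0]\|_{\mathcal H^s}+\|(1+A)^{s-1}\Box v\|_{L^1L^2}\big),\tag{5.2}
$$
*with $C$ independent of the geodesic.*

*Proof.* Let $u$ and $w$ solve the homogeneous problem. By Green's formula, (5.1) and Duhamel's formula for $v$, the quantity $|\int_0^T\!\int Q_{0k}(u,v)\bar w|$ is bounded by $\|u[0]\|_{\mathcal H^s}\|w[0]\|_{\mathcal H^{1-s}}$ times the right side of (5.2).

The construction of reflected Gaussian beams [12] gives homogeneous solutions $u_\lambda$ with two properties. First, $\limsup_{\lambda\to\infty}\lambda^{-\sigma}\|u_\lambda[0]\|_{\mathcal H^\sigma}\le C$ for $-1\le\sigma\le2$, with $C$ independent of the geodesic. Second, as $\lambda\to\infty$,
$$
(i\lambda)^{-1}\,\bar u_\lambda\,\partial u_\lambda\ dt\,dV_g\ \rightharpoonup\ \big(-1,\ g_{ij}\dot x^j(t)\big)\,\delta_{x(t)}\,dt .
$$
Take $u=w=u_\lambda$, divide by $\lambda$, and pass to the limit. ∎

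*Proof of Theorem 1.3(a).* Let $\mu$ be large, and put $\phi=\epsilon\mu^{-1/3}$, with $\epsilon$ small and fixed. Let $x(t)$ be the billiard path in the plane $x_3=0$ whose chords have length $\ell=2\sin\phi$, starting at the midpoint of a chord. Its longitude is $\vartheta(t)=\alpha t+O(\phi^3)$, where $\alpha=\phi/\sin\phi$. Its depth $\rho(t)=1-|x(t)|$ has period $\ell$, and equals $\frac12(\phi^2-t^2)+O(\phi^4)$ for $|t|\le\ell/2$. The first Fourier coefficient of $\rho$ is therefore $(\pi^{-2}+o(1))\phi^2$.

For integers $\mu\le n\le2\mu$, let $\tau_n=n+O(n^{1/3})$ be the first positive zero of $J_{n+1/2}$. Let $R_n(r)Y_n^m$ be the normalized Dirichlet eigenfunctions with eigenvalue $\tau_n^2$, with signs chosen so that $R_n'(1)=-\sqrt2\,\tau_n$. We have
$$
(rR_n)''=-\big(\tau_n^2-n(n+1)r^{-2}\big)\,rR_n,
$$
and the coefficient is $O(\mu^{4/3})$ for $0\le1-r\le\phi^2$. On this range, therefore, $r^{-1}R_n(r)=\sqrt2\,\tau_n(1-r)(1+O(\epsilon^2))$.

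Choose $m=m(n)$ such that $n-m$ is odd and
$$
\delta_n=m\alpha-\tau_n+2\pi/\ell\in[-2,2].
$$
Then $n-m=\pi/\phi+O(\mu^{1/3})$, which is positive and comparable to $\mu^{1/3}$ if $\epsilon$ is small. Let $v_n=e^{-i\tau_nt}R_nY_n^m$. On $x_3=0$ we have $\partial_3v_n=c_n\,r^{-1}R_n(r)\,e^{i(m\vartheta-\tau_nt)}$. The values of the Legendre functions at the origin give
$$
|c_n|^2=\frac{2n+1}{4\pi}\,\frac{(n+m)!!}{(n+m-1)!!}\,\frac{(n-m)!!}{(n-m-1)!!}\approx n\sqrt{n^2-m^2}\approx\mu^{5/3}.
$$
Consequently, for $\epsilon$ small and $\mu$ large,
$$
\Big|\int_0^T\partial_3v_n(t,x(t))\,dt\Big|=\sqrt2\,\tau_n|c_n|\,\Big|\int_0^T\rho(t)\,e^{-2\pi it/\ell}e^{i\delta_nt}\big(1+O(\epsilon^2)\big)dt\Big|\gtrsim\mu^{11/6}\phi^2\approx\mu^{7/6}.
$$
Let $v$ be the sum of the $v_n$, with unimodular coefficients chosen so that these integrals are positive. Then (5.2) gives $\mu^{13/6}\lesssim\mu^{s+1/2}$, which is false for $s<5/3$. ∎

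*Proof of Theorem 1.3(b).* Write the coordinates as $(x,y_1,y_2)$. Define functions of one variable $r$ by
$$
\phi_1'=\tfrac13+\tfrac16\cos r,\qquad\phi_2'=2-3\phi_1',\qquad\phi_j(0)=0,\qquad Z_j=(\phi_j')^{-1/2}e^{i\phi_j}.
$$
Then $Z_j''+K_jZ_j=0$ with $K_j$ real, smooth and periodic, and $\operatorname{Im}(Z_j'/Z_j)=\phi_j'>0$. Moreover,
$$
Z_1^{-3/2}Z_2^{-1/2}=\big((\phi_1')^3(2-3\phi_1')\big)^{1/4}e^{-ir}.
$$
The first factor on the right is a strictly increasing function of $\cos r$. Hence this periodic function has nonzero mean.

For each small dyadic $h$, consider the line $y=(h,0)$, and translate $y$ so that this line becomes $y=0$. Near it, set
$$
V=h^{-2}\big(K_1(x/h)\,y_1^2+K_2(x/h)\,y_2^2\big)\,\chi(|y|/h^2),
$$
with $\chi$ as in Section 4. These tubes are disjoint, and we put $V=0$ outside them. Then $V$ is small and Lipschitz. Let
$$
g=(1+V)^{-1}dx^2+dy_1^2+dy_2^2 .
$$
The metric is smooth near the axis of each tube. That axis is a unit speed geodesic orthogonal to $\partial_{y_1}$.

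Fix a tube. In the region $|y|\le h^2$, direct differentiation shows that
$$
a_\omega=y_1Z_1^{-3/2}Z_2^{-1/2}\exp\Big(\frac{i\omega}{2h}\sum_j\frac{Z_j'}{Z_j}\,y_j^2\Big),\qquad Z_j=Z_j(x/h),
$$
solves $2i\omega\,\partial_xa_\omega+\Delta_ya_\omega-\omega^2Va_\omega=0$. Therefore
$$
\big(\partial_t^2-(1+V)\partial_x^2-\Delta_y\big)\big(e^{i\omega(x-t)}a_\omega\big)=-e^{i\omega(x-t)}\big(2i\omega V\partial_xa_\omega+(1+V)\partial_x^2a_\omega\big).\tag{5.3}
$$
Let $\mu=h^{-3-\epsilon}$, let $\varphi\in C_0^\infty(1,2)$ have integral one, and put
$$
v=\chi(2|y|/h^2)\int e^{i\omega(x-t)}\,a_\omega\,\varphi(\omega/\mu)\,\frac{d\omega}\mu .
$$
This function has size $\varrho=(h/\mu)^{1/2}$. It decays rapidly off $|x-t|\lesssim\mu^{-1}$, and like a Gaussian off $|y|\lesssim\varrho$. Since $\varrho=h^{2+\epsilon/2}$, derivatives of the cutoff contribute $O(\mu^{-\infty})$. Thus $\|v[0]\|_{\mathcal H^s}\lesssim\mu^{s-1/2}\varrho^2=h\mu^{s-3/2}$.

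An $x$ derivative of $a_\omega$ costs $h^{-1}$, and $|V|\lesssim h^2$, so the right side of (5.3) has relative size $O(\mu)$. The same is true of the first order terms of $\Delta_g$, whose coefficients are $O(1)$ with gradients $O(h^{-2})$. One further derivative costs at most $\mu$, so by interpolation $\|\Box v\|_{L^1H^{s-1}}\lesssim h\mu^{s-3/2}$.

On the axis, $\partial_{y_1}v(t,t,0)=(Z_1^{-3/2}Z_2^{-1/2})(t/h)$. Its integral over $[0,T]$ has a nonzero limit as $h\to0$. So (5.2) gives $1\lesssim h^{1-(3+\epsilon)(s-3/2)}$, which is false if $s<11/6$ and $\epsilon$ is small. ∎

We remark that the Strichartz estimates on general domains, as in [1], play no role above, and that the flat-space theory for the forms $Q_{\alpha\beta}$ is surveyed in the introduction of [3].
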